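\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
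\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\GSO{{\rm GSO}}
\def\GSp{{\rm GSp}}
\def\PGSO{{\rm PGSO}}
\def\PGSp{{\rm PGSp}}
\def\Spin{{\rm Spin}}
\def\Std{{\rm Std}}
\def\Ind{{\rm Ind}}
\def\tr{{\rm tr}}

\title[Poles of the half-spin $L$-function of $\PGSO_{14}$]{Descent to $G_2\times G_2$ and \\ poles of the half-spin $L$-function of $\PGSO_{14}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degree $64$ half-spin $L$-function of a globally generic cuspidal representation of $\PGSO_{14}$, over any number field, has a pole at $s=1$ if and only if the representation is a weak functorial lift from $G_2\times G_2$. No local hypothesis is imposed. The two cusp forms on $G_2$ are constructed from Fourier coefficients of a residual representation of $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

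Let $F$ be a number field with ad\`ele ring $\A$, and let $\pi$ be a cuspidal automorphic representation of the split adjoint group $\PGSO_{14}$. Outside a finite set $S$ of places, $\pi_v$ is unramified and has a Satake parameter $c(\pi_v)\in\Spin_{14}(\C)$. Write $\Spin$ for one of the two half-spin representations of this group, of dimension $64$. Langlands \cite{La} showed that the Euler product
\[
L^S(s,\pi,\Spin)=\prod_{v\notin S}\det\bigl(1-\Spin(c(\pi_v))q_v^{-s}\bigr)^{-1}
\]
continues meromorphically to $\C$.

A half-spinor in general position has stabilizer $G_2(\C)\times G_2(\C)$ \cite{Po}. This gives an embedding
\[
j:G_2(\C)\times G_2(\C)\longrightarrow \Spin_{14}(\C).
\]
A pole at $s=1$ should mean that the conjectural parameter of $\pi$ fixes such a spinor. The principle of functoriality therefore predicts that the pole is accounted for by a \emph{pair} of automorphic representations of $G_2$. We prove this.

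\begin{thm}\label{T:main}
Let $\pi$ be a globally generic cuspidal representation of $\PGSO_{14}(\A)$. The following are equivalent:
\begin{itemize}
\item[(a)] $L^S(s,\pi,\Spin)$ has a pole at $s=1$.
\item[(b)] There are globally generic cuspidal representations $\tau,\tau'$ of the split group $G_2(\A)$ such that $c(\pi_v)$ is conjugate to $j(c(\tau_v),c(\tau'_v))$ for almost all $v$.
\end{itemize}
When these conditions hold, the pole is simple.
\end{thm}

In particular, there is no pole if the transfer of $\pi$ to $\GL_{14}$ is cuspidal. In \S\ref{SS:nongeneric} we explain how the endoscopic classification extends the theorem to all $\pi$ with generic Arthur parameter. We do not treat twists of the $L$-function by Hecke characters, nor the question of which pairs $(\tau,\tau')$ occur.

In lower rank, spin $L$-functions have been studied through the Rankin--Selberg integrals of Bump and Ginzburg \cite{BG} and Ginzburg \cite{Gi}, which reach $\GSp_{10}$ and $\GSO_{12}$. For generic representations of $\PGSp_6$, Ginzburg and Jiang \cite{GJ} related the pole to lifts from $G_2$; see Chenevier and Gan \cite{CG} for an approach by triality. We know of no integral representation in degree $64$, and of no earlier description of this pole. The work closest to ours is that of Hundley and Liu \cite{HL}. They extend the descent method of Ginzburg, Rallis and Soudry \cite{GRS2} to $E_7$, and descend a cusp form on $\GL_7$ to $G_2$, assuming a pole of the exterior cube $L$-function together with local conditions on the Satake parameters.

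The proof of Theorem \ref{T:main} has three parts:
\begin{itemize}
\item[(1)] The pole produces a square-integrable residual representation $\cE$ of $E_8$. Its local components are unitary, and we deduce from the classification of Barbasch and Ciubotaru \cite{BC} that $c(\pi_v)=j(a_v,b_v)$ for some $a_v,b_v\in G_2(\C)$. The idea of exploiting the unitarity of residues in this way goes back to Kim \cite{Ki}.
\item[(2)] A Fourier coefficient of $\cE$ gives cusp forms on $G_2$ whose parameter at each $v$ is $a_v$ or $b_v$.
\item[(3)] An involution in $E_8(F)$ exchanges $a_v$ and $b_v$ at all places simultaneously.
\end{itemize}

To be more precise, the nilpotent orbit of type $E_6$ in $E_8$ determines a unipotent group $U$ with a character $\psi_{f_1}$. This character is fixed by a split group $H$ of type $G_2$. For $\varphi\in\cE$ put
\[
\cD(\varphi)(g)=\int_{U(F)\backslash U(\A)}\varphi(ug)\psi_{f_1}(u)^{-1}\,du,\qquad g\in H(\A).
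\]

\begin{thm}\label{T:descent}
If $\pi$ satisfies {\rm (a)}, then $\cD(\cE)$ is a non-zero space of cuspidal functions on $H(F)\backslash H(\A)$. Moreover, {\rm (b)} holds with representations $\tau,\tau'$ neither of which is orthogonal to $\cD(\cE)$.
\end{thm}

Part (3) is the new feature. The descent lives on a single copy of $G_2$, so a constituent $\tau$ records only half of each Satake parameter. Now the Whittaker coefficient of $\cD(\varphi)$ is essentially a Fourier coefficient of $\varphi$ for the orbit $E_8(a_5)$, whose reductive centralizer $\{1,\sigma\}$ has order two. The corresponding local space of coinvariants is two-dimensional, and both $\sigma$ and the Bernstein center of $H(F_v)$ act on it. We show (Proposition \ref{P:flip}) that
\[
\sigma z\sigma=z(a_v)+z(b_v)-z
\]
for $z$ in the Bernstein center. Since $\sigma$ is a rational element, this local identity produces $\tau'$ from $\tau$.

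\section{Groups}

We use the standard tables of nilpotent orbits and their centralizers \cite{Ca,LS} and of induced orbits \cite{dGE}. The irreducible $\mathfrak{sl}_2$-module of dimension $n$ is denoted by $[n]$.

\subsection{The parabolic subgroup of type $D_7$}\label{SS:D7}
Let $G$ be the split group of type $E_8$, with split maximal torus $T$ and Killing form $\kappa$. We identify the characters and the cocharacters of $T$ with the $E_8$ lattice $\Lambda$, in which roots have norm $2$. The dual torus is $\hat T={\rm Hom}(\Lambda,\C^\times)$.

Let $\omega$ be the fundamental weight of norm $4$, and $P$ the corresponding maximal parabolic subgroup. Its Levi factor $M$ has center $\mathbb G_m$ and adjoint group $\PGSO_{14}$, and the derived group of $\hat M$ is $\Spin_{14}(\C)$. In the grading $\hat\g=\bigoplus_{|i|\le2}\hat\g_i$ defined by $\omega$, this group acts on $\hat\g_1$ by a half-spin representation and on $\hat\g_2$ by the standard representation $\Std$.

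The element $2\omega$ is the neutral element of an $\mathfrak{sl}_2$-triple of type $2A_2$. The centralizer of the triple is $(G_2\times G_2)\rtimes\Z/2$, where the involution exchanges the factors. Its intersection with $\Spin_{14}(\C)$ is the stabilizer of a generic vector in $\hat\g_1$, namely the image of $j$. We have
\begin{equation}\label{E:branch}
\Std\circ j=7\oplus7',\qquad \Spin\circ j=(1\oplus7)\otimes(1\oplus7'),
\end{equation}
for either half-spin representation. Hence $j(a,b)$ and $j(b,a)$ are conjugate in $\Spin_{14}(\C)$ for semisimple $a,b$.

\subsection{A parabolic subgroup of type $2A_2$}\label{SS:R}
Let $\eps_1,\eps_2,\eps_3$ be the weights of the standard representation of $A_2$, so that $(\eps_i,\eps_j)=\delta_{ij}-\frac13$. The roots of $G$ are the $24$ roots of $A_2^4$ together with the vectors
\[
\pm(\eps_i,\eps_j,\eps_k,0),\quad \pm(\eps_i,-\eps_j,0,\eps_k),\quad \pm(0,\eps_i,-\eps_j,\eps_k),\quad \pm(-\eps_i,0,\eps_j,\eps_k),
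\]
for arbitrary $i,j,k$. Choose $y$ with $(y,\eps_1)>0>(y,\eps_2)>(y,\eps_3)$, and put $\lambda=(0,0,y,my)$ with $m$ large. Let $R\supset T$ be the parabolic subgroup whose roots are those with $(\alpha,\lambda)\ge0$. The roots of its Levi factor $M_R$ are those of the first two copies of $A_2$. The nilradical of $\fr$ is $\fr^\perp$.

An element $\chi$ of the center of $\hat M_R$ is determined by the numbers
\[
a_i=\chi(\eps_i,\eps_i,\eps_i,0),\qquad b_i=\chi(\eps_1,-\eps_1,0,\eps_i),
\]
which are subject only to $a_1a_2a_3=b_1b_2b_3=1$. The principal triple of $\hat M_R$ is conjugate to the triple of \S\ref{SS:D7}. The center of $\hat M_R$ is a maximal torus of its centralizer, with roots $a_i^{\pm1}$, $a_i/a_j$, $b_i^{\pm1}$, $b_i/b_j$. We therefore write $\chi=(a,b)\in G_2(\C)\times G_2(\C)$.

The Richardson orbit $\cO$ of $R$ has dimension $228$. It is the even distinguished orbit $E_8(a_5)$, and the centralizer of a triple for $\cO$ has order two. For $x=Rg\in R\backslash G$ put $\fr_x=\Ad(g^{-1})\fr$, and let $x_0$ be the base point. Then $\overline\cO$ is the union of the spaces $\fr_x^\perp$. For $f'\in\cO$, the set
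\[
\cX_{f'}=\{x\in R\backslash G: f'\in\fr_x^\perp\}
\]
is finite and homogeneous under the centralizer of $f'$. So it has one or two points, permuted transitively by the group of order two.

\subsection{The subgroup $G_2$}
The roots orthogonal to the three roots $(\eps_i,\eps_i,\eps_i,0)$ form a system of type $E_6$. They are the roots of the fourth copy of $A_2$, the roots $\pm(\eps_i,\eps_j,\eps_k,0)$ with $i,j,k$ distinct, and the roots of the other three shapes with $i=j$. Order them by $\lambda$. Let $(e_1,h_1,f_1)$ be the principal triple of this subsystem in which $f_1$ is the sum of the simple root vectors. Thus $f_1\in\fr^\perp$, and adding up the positive roots gives
\begin{equation}\label{E:h1}
-h_1=(-2\eps_1,\,-2\eps_1,\,4\eps_1,\,20\eps_1-2\eps_3).
\end{equation}
The centralizer $H$ of the triple is split of type $G_2$. It has a maximal torus $T_H$ whose cocharacter lattice is spanned by the $(\eps_i,\eps_i,\eps_i,0)$. The triple is principal in the centralizer $\mathfrak f_4$ of $H$, and $\g=\h\oplus\fw$, where
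\begin{equation}\label{E:w}
\fw=\h^\perp=[3]\oplus[11]\oplus[15]\oplus[23]\oplus 7\otimes([9]\oplus[17]).
\end{equation}
So the orbit of $f_1$ is even, of dimension $216$. Let $Q=LU$ be the parabolic subgroup such that $\fl$ and $\fu$ are the zero and the positive part of $\g$ for $h_1$.

\begin{lemma}\label{L:open}
The orbit $x_0Q$ is open in $R\backslash G$, and $B^-=H\cap R$ is a Borel subgroup of $H$. The map $Y\mapsto\kappa([Y,f_1],\cdot)$ gives an exact sequence of $B^-$-modules
\begin{equation}\label{E:exact}
0\to\h/\mathfrak b^-\to\fl/(\fl\cap\fr)\to(\fu\cap\fr)^*\to0 .
\end{equation}
The image of $\chi=(a,b)$ in the dual torus of $T_H$ is $a$.
\end{lemma}

\begin{proof}
The last statement holds because the $\pm(\eps_i,\eps_i,\eps_i,0)$ are the short coroots of $H$.

We claim that $(\alpha,-h_1)\ge0$ whenever $(\alpha,\lambda)>0$. This is clear from \eqref{E:h1} for the roots of $A_2^4$. If the last coordinate of $\alpha$ is $\eps_1$, $-\eps_2$ or $-\eps_3$, it contributes $14$, $6$ or $8$, and the other coordinates contribute at least $-4$. If $\alpha=(\eps_i,\eps_j,\eps_1,0)$, the third coordinate contributes $8/3$ and the first two at least $-8/3$. If $\alpha=-(\eps_i,\eps_j,\eps_k,0)$ with $k\ne1$, these numbers are $4/3$ and $-4/3$. This proves the claim, and hence $\fr+\mathfrak q=\g$.

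It also shows that $\fu\cap\fr=\fu\cap\mathfrak m_R$. By \eqref{E:h1} this space has dimension $4$ and $h_1$-weight $2$. The Levi subalgebra $\fl$ has $24$ roots, of which $4$ lie in $M_R$, so $\fl/(\fl\cap\fr)$ has dimension $10$. The right-hand map in \eqref{E:exact} is well defined because $f_1\in\fr^\perp$. It is surjective because $[\fl,f_1]$ is the whole space of $h_1$-weight $-2$. Its kernel has dimension $6$ and contains $\h/(\h\cap\fr)$, so $\dim(H\cap R)\ge8$.

On the other hand, $H\cap R$ contains $T_H$, and the characters of $R$ restrict to a subgroup of rank two in the character group of $T_H$. The identity component of $H\cap R$ is therefore solvable. So $H\cap R$ is a Borel subgroup, and \eqref{E:exact} is exact.
\end{proof}

Let $B=T_HN$ be the Borel subgroup opposite to $B^-$. Let $(e_2,h_2,f_2)$ be a principal triple of $\h$ with $e_2\in\fn$ and $h_2\in\mathfrak t_H$. Put
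\[
(e,h,f)=(e_1+e_2,\ h_1+h_2,\ f_1+f_2),
\]
and let $V=\exp\fv$, where $\fv$ is the positive part of $\g$ for $h$. All eigenvalues of $h_1$ and $h_2$ are even, and those of $h_2$ on the $7$-dimensional representation are at most $6$ in absolute value.

\subsection{A Slodowy slice}
Let $\cS=f_1+\g^{e_1}=f_1+\h+\fw^{e_1}$. We recall three facts from \cite{GG}. The action map $G\times\cS\to\g$ is smooth. The action map $U\times\cS\to f_1+\fu^\perp$ is an isomorphism. Finally, $\cS$ meets every adjoint orbit in a symplectic subvariety. The same facts hold for any even triple.

\begin{lemma}\label{L:slice}
We have $\cS\cap\overline\cO=f_1+\cN$, where $\cN$ is the nilpotent cone of $\h$. In particular $f\in\cO$.
\end{lemma}

\begin{proof}
The intersection contains $f_1$ and has pure dimension $228-216=12$. It is stable under $H$, and under the action $s\cdot\xi=s^2\Ad(h_1(s))\xi$ of $\mathbb G_m$, which contracts it to $f_1$. Let $p$ be its projection to $\h$.

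We first show that $p^{-1}(0)=\{f_1\}$. If not, Borel's fixed point theorem gives a point $\xi=f_1+y$ of $p^{-1}(0)$, with $y\neq0$, whose $\mathbb G_m$-orbit is stable under $B$. Then $\xi$ is fixed by $N$ and by a one-dimensional subtorus of $T_H$. It is not fixed by $H$, since $f_1$ is the only nilpotent element in the Kostant slice of $\mathfrak f_4$. So $y$ has a non-zero component in a copy of $7$, and the $H$-orbit of $\xi$ has dimension at least $6$. This orbit is isotropic, because $\xi\in\h^\perp$. Hence the $G$-orbit of $\xi$ meets $\cS$ in dimension at least $12$, which forces $\xi\in\cO$. But $\cO$ is distinguished, so $\xi$ cannot be fixed by a torus.

Since the weights of $\mathbb G_m$ are positive, it follows that $p$ is finite. The image of a component of $\cS\cap\overline\cO$ is then an irreducible closed $H$-stable cone of dimension $12$. The non-regular elements of $\h$ have dimension $11$, so this cone is the closure of a regular orbit, and thus equals $\cN$. The finite set $p^{-1}(f_2)\subset f+\fw^{e_1}$ is stable under $s^2\Ad(h(s))$, which contracts $f+\fw^{e_1}$ to $f$ by \eqref{E:w}. Hence $p^{-1}(f_2)=\{f\}$. Every component therefore contains $\Ad(H)f$, and so equals $f_1+\cN$. The orbit of $f$ meets $\cS$ in dimension $12$, so it is $\cO$.
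\end{proof}

Let $\sigma\in G(F)$ be the non-trivial element centralizing $(e,h,f)$. It normalizes $V$.

\begin{cor}\label{C:x1}
There is $u\in U(F)$ such that $x_1=x_0u$ lies in $\cX_f$.
\end{cor}

\begin{proof}
The element $f$ is orthogonal to $(\fu+\h)\cap\fr=(\fu\cap\fr)+\mathfrak b^-$. So there is $\xi\in\fr^\perp(F)$ with $\xi-f\in(\fu+\h)^\perp$. The projection $f_1+\fu^\perp\to\h$ is $U$-invariant and sends $\xi$ to $f_2$. By Lemma \ref{L:slice}, $\xi=\Ad(u)f$ for some $u\in U(F)$.
\end{proof}

\section{The residual representation}

\subsection{Spherical unitary parameters}
Let $\fz\subset\hat\g$ be a reductive subalgebra. Call a semisimple element real if its eigenvalues are real. Let $\cU(\fz)$ be the set of real $\nu\in\fz$ for which the irreducible spherical representation with parameter $q^\nu$, of a split $p$-adic group with dual Lie algebra $\fz$, is unitary.

Given a real $\nu$, choose a generic element $e_\nu$ in the $1$-eigenspace of $\ad\,\nu$ on $\fz$. Complete it to a triple $(e_\nu,h_\nu,f_\nu)$ which is homogeneous for $\ad\,\nu$. Then $\nu'=\nu-h_\nu/2$ lies in the centralizer $\fz'$ of the triple in $\fz$. We need the following facts.

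\begin{itemize}
\item[(U1)] Suppose the spherical representation of $G(F_v)$ with parameter $c_0q^\nu$ is unitary, where $c_0\in\hat T$ is compact and $\nu$ is real. Then $\nu\in\cU(\fz)$, where $\fz$ is the centralizer of $c_0$ \cite{BM1,BM2}.

\item[(U2)] The set $\cU(\fz)$ is closed, and bounded modulo conjugacy. Each of its elements is conjugate to its negative. Along a segment in a Cartan subalgebra, on which some Weyl group element acts by $-1$ and the $1$-eigenspace is constant, membership in $\cU(\fz)$ is constant. Indeed the spherical modules along such a segment form a continuous family of irreducible Hermitian modules; see \cite{BM1,BC}.

\item[(U3)] If $\nu\in\cU(\fz)$ then $\nu'\in\cU(\fz')$, with one exception. When $\fz=\mathfrak e_8$ and $e_\nu$ has type $4A_1$, so that $\fz'=\mathfrak{sp}_8$, the element $\nu'$ may instead lie in an additional polyhedral region. There its dominant coordinates $0\le\nu_1\le\dots\le\nu_4$ satisfy
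\begin{equation}\label{E:extra}
\nu_1+\nu_4<1,\qquad \nu_2+\nu_3<1 .
\end{equation}
See \cite[Theorem 1.1 and \S6.4.1]{BC}, which incorporates the earlier classifications for the other types.
\end{itemize}

\begin{lemma}\label{L:unitary}
Let $\delta,\eta\in\fz$ be commuting real elements such that $\ad\,\delta$ has integral eigenvalues on $\fz$ and $(\delta,\eta)\ge0$. Suppose that $\delta+t\eta\in\cU(\fz)$ for all small $t>0$. Then $2\delta$ is the neutral element of a (possibly zero) triple in $\fz$ commuting with $\eta$. In particular $(\delta,\eta)=0$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fz$. For small $t>0$, the eigenspaces of $\nu=\delta+t\eta$ with eigenvalues $0,\pm1$ are those of $\delta$ on the centralizer of $\eta$. So $(e_\nu,h_\nu,f_\nu)$ can be chosen independently of $t$, and it commutes with $\eta$.

Suppose first that $e_\nu\ne0$, and put $\delta'=\delta-h_\nu/2$. This element has integral eigenvalues on $\fz'$, and $(\delta',\eta)=(\delta,\eta)\ge0$. If $\delta'+t\eta\in\cU(\fz')$ for all small $t$, induction gives a triple in $\fz'$ with neutral element $2\delta'$. Adding it to the first triple proves the lemma. Otherwise $\nu'=\delta'+t\eta$ satisfies \eqref{E:extra} for arbitrarily small $t$. Then the coordinates of $\delta'$ either all lie in $\{0,\pm1\}$ or all equal $\pm\frac12$. If $\delta'\neq0$, the inequalities $|\nu_i|<1$ and $\sum|\nu_i|<2$ give $(\nu',\delta')<(\delta',\delta')$, contrary to $(\delta',\eta)\ge0$. So $\delta'=0$, and again we are done.

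Now suppose that $e_\nu=0$. We must show that $\delta=0$, so assume otherwise. Some Weyl group element negates $\delta+t\eta$ for infinitely many $t$, and hence negates both $\delta$ and $\eta$. Put $\eta_r=(1-r)\eta+r\delta$. Let $r\in(0,1]$ be the least number for which some root $\alpha$ has $\alpha(\delta)=1$ and $\alpha(\eta_r)=0$, or $r=1$ if there is none. By (U2), $\delta+t\eta_r\in\cU(\fz)$ for small $t$. If there is such a root, the case already treated gives $(\delta,\eta_r)=0$, which is false. If there is none, then $(1+t)\delta\in\cU(\fz)$. No root equals $1$ on $s\delta$ for $s>1$, so this whole ray lies in $\cU(\fz)$, contradicting boundedness.
\end{proof}

\subsection{Eisenstein series}
Say that a cuspidal representation $\pi$ of $\PGSO_{14}$ is \emph{of generic type} if, for almost all $v$, the classes $\Std(c(\pi_v))$ are the Satake parameters of an isobaric sum of unitary cuspidal representations of general linear groups. Globally generic representations are of generic type \cite{CKPSS}. For such $\pi$, by \cite{JS}, the function $L^S(s,\pi,\Std)$ is finite and non-zero for real $s>1$. Moreover, for almost all $v$, we have $c(\pi_v)=c_0q_v^\mu$ with $c_0$ compact and $\mu=(\mu_1,\dots,\mu_7)$ real, $|\mu_i|<\frac12$.

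Regard $\pi$ as a representation of $M(\A)$, and form the Eisenstein series induced from $\pi\otimes|\omega|^s$. We choose the identification of the adjoint group of $M$ with $\PGSO_{14}$ so that, outside $S$, the standard intertwining operator contributes the factor
\begin{equation}\label{E:ct}
\frac{L^S(s,\pi,\Spin)\,L^S(2s,\pi,\Std)}{L^S(s+1,\pi,\Spin)\,L^S(2s+1,\pi,\Std)} .
\end{equation}
For a finite place $v$, view $\chi=(a,b)$ as an unramified character of $R(F_v)$, and let $I(\chi)=I(a,b)$ be the normalized induced representation of $G(F_v)$.

\begin{prop}\label{P:residue}
Let $\pi$ be of generic type, and suppose that $L^S(s,\pi,\Spin)$ has a pole at $s=1$. Then the pole is simple, and the Eisenstein series has non-zero square-integrable residues at $s=1$. Let $\cE$ be an irreducible summand of the space of residues. For almost all $v$ there are $a_v,b_v\in G_2(\C)$ such that $c(\pi_v)$ is conjugate to $j(a_v,b_v)$ and $\cE_v$ is a subquotient of $I(a_v,b_v)$.
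\end{prop}

\begin{proof}
Let $s_0\ge1$ be the largest real pole of $L^S(s,\pi,\Spin)$. Then \eqref{E:ct} has a pole at $s_0$ of at least the same order. The local intertwining operators at the places in $S$ do not vanish identically at any point. Hence the Eisenstein series has a pole at $s_0$ of at least that order. By \cite[IV.3.11--3.12]{MW2}, the pole is simple, the residues are square-integrable, and $w\pi\cong\pi$, where $w$ is the non-trivial element of the relative Weyl group of $M$.

For almost all $v$, an irreducible summand $\cE$ of the space of residues has a spherical unitary component $\cE_v$ with parameter $c_0q_v^{s_0\omega+\mu}$. Let $\fz$ be the centralizer of $c_0$ in $\hat\g$, and put
\[
\eta=(s_0-1)\omega+\mu,\qquad \nu_t=\omega+t\eta\quad(0<t\le1).
\]
By (U1), $\nu_1\in\cU(\fz)$. Since $w\pi\cong\pi$, some Weyl group element fixes $c_0$ and $\mu$ and negates $\omega$. Since $\pi_v$ is unitary, another one fixes $c_0$ and $\omega$ and negates $\mu$. Their product negates every $\nu_t$. It lies in the Weyl group of $\fz$, because $\hat G$ is simply connected.

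Let $\alpha$ be a root and $i=\alpha(\omega)$. Then $\alpha(\nu_t)=i+t\,i(s_0-1)+t\,\alpha(\mu)$. Here $|\alpha(\mu)|$ is less than $1$, $\frac74$ or $\frac12$ according as $|i|=0$, $1$ or $2$. It follows that $\alpha(\nu_t)=1$ exactly when $i=1$ and $\alpha(\eta)=0$. This condition does not involve $t$, so $\nu_t\in\cU(\fz)$ for all $t\in(0,1]$ by (U2).

Since $(\omega,\eta)=4(s_0-1)\ge0$, Lemma \ref{L:unitary} applies. It shows that $s_0=1$, and that $c(\pi_v)$ commutes with a triple with neutral element $2\omega$. By \S\ref{SS:D7}, $c(\pi_v)$ is conjugate to some $j(a_v,b_v)$. By \S\ref{SS:R}, $c(\pi_v)q_v^\omega$ is the parameter of the spherical subquotient of $I(a_v,b_v)$.
\end{proof}

\section{Local descent}\label{S:local}

Fix a non-trivial character $\psi$ of $F\backslash\A$. For $\xi\in\g$, put $\psi_\xi(\exp X)=\psi(\kappa(\xi,X))$ on any subgroup where this is a character. In this section $k=F_v$, with ring of integers $\fo$ and uniformizer $\varpi$, and groups are identified with their $k$-points. We exclude finitely many $v$. Thus we may assume that the residue characteristic is large, that $\psi$ is unramified, and that the finitely many elements, subgroups, perfect pairings and immersions used below extend over $\fo$.

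\subsection{Twisted coinvariants}
Let $N'$ be a unipotent subgroup with a character $\psi_\xi$. Call an orbit $xN'\subset R\backslash G$ \emph{relevant} if $\psi_\xi$ is trivial on the stabilizer of $x$, that is, if $\fr_x^\perp$ meets $\xi+\fn'^\perp$. Only relevant orbits contribute to $I(\chi)_{N',\psi_\xi}$ \cite[\S6]{BZ}. If there are finitely many, this space has a filtration with one line for each of them. In particular,
\begin{equation}\label{E:vanish}
I(\chi)_{N',\psi_\xi}\ne0\quad\Longrightarrow\quad(\xi+\fn'^\perp)\cap\overline\cO\ne\emptyset .
\end{equation}

\begin{lemma}\label{L:dim}
The space $I(\chi)_{V,\psi_f}$ has dimension $|\cX_f(k)|$. The same holds for any $f'\in\cO(k)$, with the unipotent group attached to a triple for $f'$. If the dimension is $2$, then $\sigma$ acts with trace $0$.
\end{lemma}

\begin{proof}
The Slodowy slice at $f$ meets $\overline\cO$ only in $f$. Hence $(f+\fv^\perp)\cap\overline\cO=\Ad(V)f$, and the relevant orbits are the $xV$ with $x\in\cX_f(k)$. Each such $x$ is fixed by the cocharacter $h$, which contracts $xV$ to $x$. So these orbits are distinct. If there are two, $\sigma$ interchanges them. They then have the same dimension, and the space of coinvariants is a direct sum of two lines interchanged by $\sigma$.
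\end{proof}

\subsection{Exchange of roots}\label{SS:exchange}
We pass from $UN$ to $V$ by the root exchange of \cite{GRS2}, organized as a deformation in the manner of \cite{GGS}. For $0\le t\le1$, grade $\g$ by $h_1+th_2$. Let $\fw_{>1}$ and $\fw_1$ be the parts of $\fw$ of weight $>1$ and of weight $1$, and put
\[
\fn_t=\fn+\fw_{>1},\qquad N_t=\exp\fn_t .
\]
Elements of $\g$ of weight $>2$ lie in $\fn_t$ and are orthogonal to $f$, and $f$ is orthogonal to $[\h,\fw]$. So $\fn_t$ is a subalgebra, and $\psi_f$ is a character of $N_t$. We have $N_0=UN$ and $N_1=V$.

The group $N_t$ changes at finitely many $t\in(0,1)$. At such a value write $\fw_1=\fx\oplus\fy$, where $h_2$ is positive on $\fx$ and negative on $\fy$. Just before and just after $t$, the subalgebras are
\[
\fn_{t^-}=\fn_t+\fy,\qquad \fn_{t^+}=\fn_t+\fx .
\]
We have $[\fw_1,\fn_t+\fw_1]\subset\fn_t$, and $f$ is orthogonal to $[\fw_1,\fn_t]$. On $\fw_1$ the form $\kappa(f,[X,Y])$ equals $\kappa(f_1,[X,Y])$, so $\fx$ and $\fy$ are isotropic. The form is non-degenerate, since by \eqref{E:w} all weights on $\fw^{f_1}$ are negative. Thus we have two polarizations of a Heisenberg group. For any smooth representation $\Pi$ of $G$, the map
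\begin{equation}\label{E:step}
\Pi_{N_{t^+},\psi_f}\longrightarrow\Pi_{N_{t^-},\psi_f},\qquad [\phi]\longmapsto\int_\fx[\exp(X)\phi]\,dX,
\end{equation}
is therefore an isomorphism. Its inverse is the analogous integral over $\fy$. Here $\fx(\fo)$ and $\fy(\fo)$ have volume one. Composing these maps gives a functorial isomorphism
\[
r:\Pi_{V,\psi_f}\longrightarrow\Pi_{UN,\psi_f},
\]
by which we let $\sigma$ act on $\Pi_{UN,\psi_f}$.

This action is easy to compute on the vectors used by M{\oe}glin and Waldspurger \cite{MW1}. Let $n\ge0$, and replace $\psi$ by $\psi(\varpi^{-2n}\,\cdot\,)$. For $n\geq 1$, $\psi_f$ is then a character of $K_n=\exp(\varpi^n\g(\fo))$. For $n=0$ we take $K_0=G(\fo)$ with the trivial character. In both cases $\sigma$ preserves the group and its character.

\begin{lemma}\label{L:Kn}
If $K_n$ acts on $\phi\in\Pi$ by this character, then $\sigma[\phi]=[\sigma\phi]$ in $\Pi_{UN,\psi_f}$. If $n=0$, each map \eqref{E:step} sends $[\phi]$ to $[\phi]$.
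\end{lemma}

\begin{proof}
Let $Y\in\varpi^n\fy(\fo)$. Since $\exp Y$ fixes $\phi$, the class $[\exp(X)\phi]$ in \eqref{E:step} is unchanged on multiplication by $\psi_f(\exp[Y,X])$. So it vanishes unless $X\in\varpi^n\fx(\fo)$, and in that case it equals $[\phi]$. Hence $r[\phi]=c_n[\phi]$ for a constant $c_n\ne0$, with $c_0=1$. The same applies to $\sigma\phi$.
\end{proof}

\subsection{The Bernstein center and the involution}
Let $\mathcal Z$ be the algebra of regular class functions on $G_2(\C)$. It is the factor of the Bernstein center of $H$ attached to the unramified principal series. It acts functorially on smooth representations of $H$, and hence on $\Pi_{UN,\psi_f}$.

\begin{prop}\label{P:flip}
The set $\cX_f$ consists of two $F$-rational points. For all $\chi=(a,b)$ and $z\in\mathcal Z$, the following identities hold on the two-dimensional space $W_\chi=I(\chi)_{UN,\psi_f}$:
\begin{equation}\label{E:flip}
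(z-z(a))(z-z(b))=0,\qquad \sigma z\sigma=z(a)+z(b)-z .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: an eigenline.} The open set $x_0Q$ fibers over the flag variety $(L\cap R)\backslash L$, and the fibers are $U$-orbits. Those which are relevant for $\psi_{f_1}$ lie over the closed $H$-stable subscheme defined by $f_1\perp\fu\cap\fr_x$. By \eqref{E:exact}, the tangent space of this subscheme at the base point is $\h/\mathfrak b^-$. So $B^-\backslash H$ is one of its connected components. Let $\Omega$ be the open set obtained from $x_0Q$ by removing the fibers over the other components. Let $I(\Omega)\subset I(\chi)$ be the $UH$-submodule of sections with support in $\Omega$. Put
\begin{equation}\label{E:A}
A(\phi)(g)=\int_{(U\cap R)\backslash U}\phi(yg)\psi_{f_1}(y)^{-1}dy,\qquad g\in H .
\end{equation}
Then $A$ identifies $I(\Omega)_{U,\psi_{f_1}}$ with a principal series of $H$. The group $B^-$ acts on the left through
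\[
\chi\cdot|\det(\g/\fr)|^{-1/2}\,|\det(\fu/\fu\cap\fr)|=\chi\cdot|\det(\h/\mathfrak b^-)|^{-1/2}.
\]
Here we used \eqref{E:exact}, the decomposition $\g/\fr=\fl/(\fl\cap\fr)\oplus\fu/(\fu\cap\fr)$, and the fact that $H$ acts on $\fu$ with determinant one. So this is the normalized principal series with parameter $a$. Its Whittaker coinvariants are one-dimensional. By exactness, the image of $I(\Omega)$ in $W_\chi$ is a line on which $z$ acts by $z(a)$.

\smallskip
\emph{Step 2: the other eigenvalue.} For $\chi$ in general position, $I(\chi)$ is irreducible and spherical. Its isomorphism class is then unchanged if we conjugate $a$ or $b$, or interchange them, because these operations are induced by the centralizer of the triple of type $2A_2$. So $z(b)$ is also an eigenvalue, and $\dim W_\chi\ge2$. By Lemma \ref{L:dim} and Corollary \ref{C:x1}, $\cX_f$ consists of the two rational points $x_1$ and $x_1\sigma$. Moreover $\dim W_\chi=2$ and $\tr\,\sigma=0$ for all $\chi$.

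The proof of Lemma \ref{L:dim} applies equally to the universal unramified character. Thus the $W_\chi$ are the fibers of a free module of rank two over the ring of regular functions of $\chi$, on which $\sigma$ and $z$ act. It follows that the characteristic polynomial of $z$ is $(X-z(a))(X-z(b))$ for every $\chi$, and that $\tr(\sigma z)$ is a regular function of $\chi$. Two traceless $2\times2$ matrices anticommute if their product is traceless. It therefore remains to prove that $\tr(\sigma z)=0$.

\smallskip
\emph{Step 3: a regular function.} If $a$ and $b$ are not conjugate, $W_\chi$ is the sum of two eigenlines for $\mathcal Z$. Let $\alpha(\chi)$ be the diagonal entry of $\sigma$ at the line for $a$. Since $\tr\,\sigma=0$,
\[
\tr(\sigma z)=\alpha(\chi)\,\bigl(z(a)-z(b)\bigr).
\]
Hence $\alpha$ is regular away from the locus where $a$ and $b$ are conjugate. That locus has codimension two, so $\alpha$ is a Laurent polynomial in $\chi$. By the invariance noted in Step 2, $\alpha$ is invariant under the Weyl group of $G_2\times G_2$, and $\alpha(b,a)=-\alpha(a,b)$.

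\smallskip
\emph{Step 4: a bound.} Let $\phi^\circ_{|\chi|}$ be the normalized spherical section for $|\chi|$. The group $UN$ lies in a maximal unipotent subgroup normalized by $T$, and $x_0UN$ is closed in the corresponding Bruhat cell. On this cell, the standard height attached to an ample line bundle on $R\backslash G$ is at least $1$, and it dominates a positive power of the affine norm. So there is an open cone $\mathcal C$, with vertex at some positive character $\chi_0$, such that for $|\chi|\in\mathcal C$ we have $\phi^\circ_{|\chi|}\le\phi^\circ_{\chi_0}$ on $UN$, and $\phi^\circ_{\chi_0}$ is integrable on $(U\cap R)\backslash UN$. For such $\chi$ the integral
\[
\ell(\phi)=\int_{(U\cap R)\backslash UN}\phi(y)\psi_f(y)^{-1}dy
\]
converges for all $\phi\in I(\chi)$. It is the Jacquet integral of $A(\phi)$, so $\ell\circ z=z(a)\ell$.

Now replace $\psi$ by $\psi(\varpi^{-2n}\,\cdot\,)$, with $n\geq 1$ so large that $x_1K_n\subset\Omega$. This does not change $\alpha$, since the replacement is effected by $h(\varpi^n)$, which commutes with $\sigma$ and $\mathcal Z$ and normalizes every $N_t$. Recall that $x_1=x_0u$ with $u\in U(\fo)$. Because $f\in\fr_{x_1}^\perp$, there is a section $\phi_1\in I(\Omega)$ supported on $RuK_n$ with $\phi_1(ug)=\psi_f(g)$ for $g\in K_n$. The integrand of $\ell(\phi_1)$ is supported on the image of $u(K_n\cap UN)$ and is constant there. So $\ell(\phi_1)$ is non-zero and independent of $\chi$. By Step 1 and Lemma \ref{L:Kn},
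\[
\alpha(\chi)=\ell(\sigma\phi_1)/\ell(\phi_1).
\]
Since $\sigma\in G(\fo)$, we have $|\sigma\phi_1|\le\phi^\circ_{|\chi|}$. Thus $\alpha$ is bounded on the set where $|\chi|\in\mathcal C$.

Averaging over unitary twists of $\chi$ shows that each monomial of $\alpha$ is bounded on this set. So each exponent of $\alpha$ is non-positive on an open cone of directions. The set of exponents is stable under the Weyl group of $G_2\times G_2$, and every orbit of this group has sum zero. Hence every exponent vanishes on the cone, and $\alpha$ is constant. Since $\alpha(b,a)=-\alpha(a,b)$, it is zero.
\end{proof}

\section{Global descent}

From now on $\pi$ is globally generic and satisfies (a), and $\cE$ is the space of smooth vectors of the representation in Proposition \ref{P:residue}. Enlarge $S$ so that that proposition and Section \ref{S:local} apply at all $v\notin S$. By exactness, \eqref{E:vanish} and \eqref{E:flip} hold with $\cE_v$ in place of $I(a_v,b_v)$. Put
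\[
\mathcal W_t(\varphi)=\int_{N_t(F)\backslash N_t(\A)}\varphi(y)\psi_f(y)^{-1}dy .
\]
Then $\mathcal W_0(\varphi)$ is the Whittaker coefficient of $\cD(\varphi)$, and $\mathcal W_1$ is invariant under $\sigma\in G(F)$.

\subsection{Non-vanishing}

\begin{prop}\label{P:nonzero}
The functional $\mathcal W_1$ is non-zero on $\cE$.
\end{prop}

\begin{proof}
The constant term of $\cE$ along $P$ is non-zero and takes values in a twist of $w\pi$, which is globally generic. So $\cE$ has a non-zero degenerate Whittaker coefficient attached to a principal nilpotent element $f_M$ of $\mathfrak m$. By \cite[Theorem C]{GGS}, the Fourier coefficient attached to $f_M$ and a neutral element $h_M$ is then non-zero as well. The orbit of $f_M$ is $D_7$, of dimension $226$.

The centralizer of the triple of $f_M$ is a split $\mathfrak{sl}_2$ with neutral element $\omega$. Write $\g(i,l)$ for the space of $h_M$-weight $i$ and $\omega$-weight $l$. Then $|l|\le2$. The standard representation restricts to $[13]\oplus[1]$, so $\dim\g(0,2)=\dim\g(2,2)+1$. A half-spin representation restricts to $[22]\oplus[16]\oplus[12]\oplus[10]\oplus[4]$. So the space of $h_M$-weight $1$ is the sum of an odd number (five) of copies of the two-dimensional representation of the centralizer. These are the hypotheses of \cite[Corollary 6.6]{JLS}. Its conclusion is that $\cE$ has a non-zero Fourier coefficient attached to $f'=f_M+y$, for some non-zero nilpotent $y$ in the centralizer.

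The orbit of $f'$ is strictly larger than $D_7$. By \eqref{E:vanish}, and contraction by the neutral element of $f'$, we have $f'\in\overline\cO$. Comparing dimensions gives $f'\in\cO(F)$.

The $G(F)$-orbit of $f'$ is determined by a class $\gamma\in H^1(F,\{1,\sigma\})$, and $\cX_{f'}$ is the twist of $\cX_f$ by $\gamma$. By Proposition \ref{P:flip}, $\cX_f$ is the trivial torsor under $\{1,\sigma\}$. By Lemma \ref{L:dim}, $\cX_{f'}$ has a point over $F_v$ for almost all $v$. So $\gamma$ is trivial almost everywhere, and hence trivial. Thus $f'$ is $G(F)$-conjugate to $f$.
\end{proof}

\subsection{Cuspidality}

\begin{prop}\label{P:cusp}
Every function in $\cD(\cE)$ is cuspidal.
\end{prop}

\begin{proof}
Let $\zeta\ne0$ be a cocharacter of $T_H$, and let $\fn'$ be the positive part of $\h$ for $\zeta$. For $t\ge0$, grade $\g$ by $h_1+t\zeta$ and put $\fn'_t=\fn'+\fw_{>1}$. As in \S\ref{SS:exchange}, this is a subalgebra, and $\psi_{f_1}$ is a character of $N'_t=\exp\fn'_t$. Let $C_t$ be the corresponding Fourier coefficient on $\cE$. We must show that $C_0=0$.

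For large $t$, $C_t$ factors through the constant term along the parabolic subgroup of $G$ defined by $\zeta$. This is a proper parabolic subgroup whose Levi factor contains $E_6$, so that Levi factor contains no conjugate of $M$. Hence $C_t=0$ for large $t$.

Let $t>0$ be a value where $N'_t$ changes, and suppose that $C_{t^+}=0$. It is enough to show that $C_t=0$, since this implies $C_{t^-}=0$. Write $\fw_1=\fx\oplus\fy$ according to the sign of $\zeta$. The form $\kappa(f_1,[X,Y])$ on $\fw_1$ now has a radical $\fx_0=\fw_1\cap\g^{f_1}\subset\fx$, and it pairs $\fx/\fx_0$ perfectly with $\fy$. Expand $C_t$ in a Fourier series along $\fx$. The characters which are trivial on $\fx_0$ are conjugate to $\psi_{f_1}$ under $\exp\fy(F)$, so their coefficients vanish with $C_{t^+}$. By \eqref{E:vanish}, the other coefficients vanish if every
\[
\xi\in\overline\cO\cap\bigl(f_1+(\fn'_t)^\perp\bigr)
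\]
is orthogonal to $\fx_0$.

All weights in $\xi-f_1$ are at least $-1$. Let $\xi_{-1}$ be the component of weight $-1$. Multiplying the component of weight $i$ by $s^{i+2}$, for every $i$, gives an arc $f_1+s\xi_{-1}+\cdots$ in $\overline\cO$. So $\xi_{-1}$ lies in the Zariski tangent space of $\overline\cO$ at $f_1$. By Lemma \ref{L:slice} and the smoothness of $G\times\cS\to\g$, that space is $[\g,f_1]+\h$. It is orthogonal to $\fx_0\subset\fw^{f_1}$, as required.
\end{proof}

\subsection{The global involution}
Write $\cE=\cE_S\otimes\cE^S$, and let $\varphi^\circ\in\cE^S$ be the spherical vector. By Lemma \ref{L:Kn}, the local involutions $\sigma$ combine to an involution $\sigma^S$ of the restricted tensor product
\[
W^S=\bigotimes_{v\notin S}(\cE_v)_{UN,\psi_f},
\]
and $\sigma^S$ fixes $[\varphi^\circ]$. For $\varphi_S\in\cE_S$, we regard $\mathcal W_0(\varphi_S\otimes\cdot)$ as a functional on $W^S$.

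\begin{lemma}\label{L:global}
The functional $\mathcal W_0$ is non-zero. For each $\varphi_S\in\cE_S$ there is $\varphi'_S\in\cE_S$ such that
\[
\mathcal W_0(\varphi_S\otimes\phi)=\mathcal W_0(\varphi'_S\otimes\sigma^S\phi)\qquad\text{for all }\phi\in W^S .
\]
\end{lemma}

\begin{proof}
At each value of $t$ in \S\ref{SS:exchange}, Fourier expansion along $\fy$ gives the root exchange identity \cite[\S7.1]{GRS2}
\[
\mathcal W_{t^+}(\varphi)=\int_{\fx(\A)}\mathcal W_{t^-}(\exp(X)\varphi)\,dX .
\]
The integral over the places in $S$ can be absorbed into the vector, independently of the component outside $S$. Indeed, by the Dixmier--Malliavin theorem, $\varphi_S$ is a finite sum of vectors $\int\Phi_i(y)\,y\varphi_i\,dy$ with $\Phi_i\in C_c^\infty(N_{t^-}(F_S))$. The function
\[
\hat\Phi_i(X)=\int\Phi_i(y)\,\psi_f\bigl(\exp(X)\,y\exp(-X)\bigr)\,dy
\]
is a Schwartz function on $\fx(F_S)$. Integrating over $\fx(F_S)$ amounts to replacing $\varphi_S$ by $\sum_i\int\hat\Phi_i(X)\exp(X)\varphi_i\,dX\in\cE_S$. Outside $S$ the integral is the product of the maps \eqref{E:step}. The same statements hold with $\fx$ and $\fy$ interchanged.

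It follows from Proposition \ref{P:nonzero} that $\mathcal W_0\ne0$. For the second assertion, pass from $\mathcal W_0$ to $\mathcal W_1$, use the invariance of $\mathcal W_1$ under $\sigma$, and pass back.
\end{proof}

\section{Functoriality and consequences}

\subsection{The two factors}

\begin{proof}[Proof of Theorem \ref{T:descent}]
The space $\cD(\cE)$ is cuspidal by Proposition \ref{P:cusp} and non-zero by Lemma \ref{L:global}. After enlarging $S$, choose $\varphi=\varphi_S\otimes\varphi^\circ$ with $\mathcal W_0(\varphi)\ne0$. Put $\varphi'=\varphi'_S\otimes\varphi^\circ$, with $\varphi_S'$ as in Lemma \ref{L:global}.

The function $\cD(\varphi)$ is cuspidal and of uniform moderate growth. So it is a smooth vector in the cuspidal $L^2$-space of $H$, and it is spherical outside $S$. Decompose it according to systems of Satake parameters $c=(c_v)_{v\notin S}$, and let $m(c)$ be the Whittaker coefficient of the $c$-component. Then $\sum_c|m(c)|<\infty$. Define $m'(c)$ in the same way from $\varphi'$. We regard $m$ and $m'$ as finite atomic measures on the product of the spherical unitary duals of the groups $H(F_v)$, $v\notin S$. This product is compact. By the Stone--Weierstrass theorem, a measure on it is determined by its integrals against the functions $z=\prod_vz_v$, where $z_v\in\mathcal Z$ and almost all $z_v$ equal $1$. These integrals are
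\[
\int z\,dm=\mathcal W_0(\varphi_S\otimes z[\varphi^\circ]),\qquad \int z\,dm'=\mathcal W_0(\varphi'_S\otimes z[\varphi^\circ]).
\]

By the first identity in \eqref{E:flip}, both measures are annihilated by $(z_v-z_v(a_v))(z_v-z_v(b_v))$, for all $v$ and $z_v$. So they are supported on $\prod_v\{a_v,b_v\}$, where $a_v$ and $b_v$ now denote conjugacy classes. Let $c\mapsto c^\sharp$ be the involution of this set which interchanges $a_v$ and $b_v$ at every $v$. Lemma \ref{L:global} and the second identity in \eqref{E:flip} give
\[
\int z\,dm=\int\prod_v\bigl(z_v(a_v)+z_v(b_v)-z_v\bigr)\,dm'=\int z(c^\sharp)\,dm'(c).
\]
Hence $m(c)=m'(c^\sharp)$ for all $c$.

Since $\sum_cm(c)=\mathcal W_0(\varphi)\ne0$, there is $c$ with $m(c)=m'(c^\sharp)\ne0$. So there are globally generic cuspidal representations $\tau$ and $\tau'$, with parameters $c$ and $c^\sharp$, which are not orthogonal to $\cD(\varphi)$ and $\cD(\varphi')$ respectively. At each $v\notin S$ the pair $(c(\tau_v),c(\tau'_v))$ is $(a_v,b_v)$ or $(b_v,a_v)$. In either case its image under $j$ is conjugate to $c(\pi_v)$, by \S\ref{SS:D7}.
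\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We have shown that (a) implies (b) and that the pole is simple. Assume (b). By \eqref{E:branch}, for $S$ large,
\begin{equation}\label{E:factor}
L^S(s,\pi,\Spin)=\zeta_F^S(s)\,L^S(s,\tau,7)\,L^S(s,\tau',7)\,L^S(s,\tau\times\tau',7\otimes7).
\end{equation}
A globally generic cuspidal representation of $G_2$ has a weak transfer to $\GL_7$ which is an isobaric sum of unitary cuspidal representations. This follows from the theta lifts of \cite{GRS1,GJ} combined with \cite{CKPSS}. By \cite{JS,Sh}, none of the last three factors in \eqref{E:factor} vanishes at $s=1$. So the product has a pole there. Restoring finitely many Euler factors cannot remove it.
\end{proof}

\begin{cor}
Let $\pi$ be globally generic, and let $\Pi$ be its transfer to $\GL_{14}$. If $L^S(s,\pi,\Spin)$ has a pole at $s=1$, then $\Pi=\Pi_\tau\boxplus\Pi_{\tau'}$, where $\Pi_\tau$ and $\Pi_{\tau'}$ are transfers from $G_2$ to $\GL_7$. They have no cuspidal constituent in common, and neither contains the trivial character. In particular, $L^S(s,\pi,\Spin)$ is holomorphic at $s=1$ if $\Pi$ has a cuspidal constituent of degree greater than $7$, or if $L^S(s,\pi,\Std)$ has a pole at $s=1$.
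\end{cor}

\begin{proof}
The decomposition follows from \eqref{E:branch} and \cite{JS}. Since the pole is simple, the last three factors in \eqref{E:factor} are holomorphic at $s=1$.
\end{proof}

\subsection{Non-generic representations}\label{SS:nongeneric}
This last remark, unlike the rest of the paper, depends on the endoscopic classification \cite{Ar,Xu} and on the hypotheses underlying it. Let $\pi$ be of generic type, but not necessarily globally generic, and suppose that (a) holds.

By descent \cite{GRS2}, the Arthur parameter of the restriction of $\pi$ to $\SO_{14}$ belongs to a globally generic cuspidal representation. This extends to a globally generic cuspidal representation $\pi'$ of $\PGSO_{14}$. Xu \cite{Xu} shows that the global packet of the similitude group above a given generic parameter is unique up to twist. So after twisting $\pi'$, the classes $c(\pi'_v)$ and $c(\pi_v)$ agree up to the outer automorphism for almost all $v$. By Proposition \ref{P:residue} and \eqref{E:branch}, the outer automorphism fixes $c(\pi_v)$. Hence $\pi'$ and $\pi$ are nearly equivalent. If (a) holds for a set $S$ outside which they agree, Theorem \ref{T:main} for $\pi'$ gives (b) for $\pi$.

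\end{document}
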